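\documentclass{amsart}
\usepackage{enumerate}
\usepackage{amssymb}

\newcommand{\ie}{{\em i.e.\ }}
\newcommand{\cf}{{\em cf.\ }}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Ga}{\mathbf{G}_{a}}
\newcommand{\ra}{\rightarrow}
\newcommand{\ca}{{\mathcal A}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\ci}{{\mathcal I}}
\newcommand{\ck}{{\mathcal K}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\ct}{{\mathcal T}}
\newcommand{\cv}{{\mathcal V}}
\newcommand{\cx}{{\mathcal X}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\Hom}{\operatorname{\mathsf{Hom}}}
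\newcommand{\Aut}{\operatorname{\mathsf{Aut}}}
\newcommand{\Spec}{\operatorname{\mathsf{Spec}}}
\newcommand{\Coh}{\operatorname{\mathsf{Coh}}}
\newcommand{\Lie}{\operatorname{\mathsf{Lie}}}
\newcommand{\sHom}{{\mathcal H}om}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\wt}{\widetilde}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{Characterizing compact generation for algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the unbounded derived category of an algebraic stack with affine stabilizers, of finite type over an excellent ring, is compactly generated. One obstruction was known: a copy of the additive group in a stabilizer of positive characteristic. We find a second one, which cannot be read off the stabilizers: an automorphism of order $p$, over a discrete valuation ring of characteristic $p$, which is trivial at the generic point. It yields a smooth Deligne--Mumford stack of dimension one whose derived category is not compactly generated, and not even dualizable. We then prove that there is no third obstruction, in equal or in mixed characteristic, and with no separation hypothesis on the diagonal.
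\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations}

The derived category $\cd(X)$ of complexes with quasi-coherent cohomology on a quasi-compact and quasi-separated scheme is compactly generated \cite{Neeman1996, BondalVandenBergh}. Grothendieck duality and the localization theorem in K-theory can both be based on this fact. For algebraic stacks it may fail, and it is a basic problem to decide when it holds. The following is known.
\begin{enumerate}[1)]
\item J.~Hall, A.~Neeman and D.~Rydh \cite[Theorem 1.1]{HNR} proved that it fails if $X$ is \emph{poorly stabilized}, \ie if the stabilizer of some geometric point of positive characteristic contains $\Ga$.
\item It holds if the diagonal is quasi-finite and separated \cite[Theorem A]{HR17}.
\item Poor stabilization is the only obstruction for classifying stacks over a field \cite[Theorem A]{HR15}. By a theorem of J.~Alper, J.~Hall, D.~Halpern-Leistner and D.~Rydh \cite[Theorem 1.12]{AHHR}, it is also the only one if the diagonal is affine and all closed points have positive characteristic.
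\item For noetherian stacks with quasi-affine diagonal, G.~Stefanich \cite{Stefanich} showed that it is the only obstruction to the weaker property of being \emph{dualizable}. This extends work of V.~Drinfeld and D.~Gaitsgory \cite{DG} in characteristic zero.
\item For regular stacks there are further results. J.~Hall \cite[Theorem 2.1]{Hall} treats the case of finite cohomological dimension, under mild additional hypotheses. P.~Lank \cite{Lank} constructs a perfect generator when the diagonal is quasi-finite.
\end{enumerate}
All this suggests that compact generation depends only on the stabilizers. Our first aim is to show that it does not, and our second aim is to give the correct criterion. We work with stacks satisfying the following hypothesis:
\begin{enumerate}
\item[$(*)$] $X$ is noetherian with affine stabilizers, and either it is of finite type over an excellent ring or its diagonal is quasi-affine.
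\end{enumerate}
We prove (Theorem \ref{main}) that for such a stack $\cd(X)$ is compactly generated if and only if it is dualizable, and that this happens if and only if the next two conditions hold:
\begin{enumerate}
\item[(A)] $X$ is not poorly stabilized.
\item[(B)] If $V$ is a discrete valuation ring of characteristic $p>0$ and $x\in X(V)$, then no automorphism of $x$ of order $p$ becomes trivial over the fraction field of $V$.
\end{enumerate}
Condition (B) fails already for a smooth Deligne--Mumford stack of dimension one. Thus ``separated'' cannot be dropped in 2), and the hypotheses on the diagonal in 3) and 4) cannot be weakened to ``affine stabilizers''. If the diagonal is separated, then (B) is automatic. In that case the theorem removes from 3) the restrictions on the characteristic and on the diagonal, for stacks satisfying $(*)$, and it replaces ``dualizable'' by ``compactly generated'' in 4). We do not treat non-affine stabilizers, non-noetherian stacks or derived stacks.

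One ingredient comes from the work of P.~Nicol\'as and M.~Saor\'in on recollements \cite[section 6]{NS}, which builds on that of H.~Krause \cite{Krause2000, Krause2005}. A smashing subcategory may contain no non-zero compact object, but it is always controlled by an idempotent ideal of \emph{morphisms}, and it is generated by Milnor colimits of sequences of these morphisms. We use this to obtain an obstruction to dualizability: we show that every compact morphism vanishes at a certain point. Similar sequences appear in section \ref{additive}. To extend a compact object across a recollement, we first extend it to a sequence of morphisms which factor locally through perfect complexes, and we then extract an object from two consecutive terms.

\subsection{Contents}

In section \ref{prelim} we fix the notation and collect the results that we quote. In section \ref{obstruction} we introduce \emph{ghost automorphisms} and prove that (B) is necessary. Sufficiency is proved by adding one stratum at a time, and strata come in two types. Section \ref{toric} deals with those whose stabilizers contain a torus of finite index. There we algebraize the formal neighbourhood of the stratum, with the methods of \cite{AHR20, AHR, HR19}, and show that (B) makes the result of finite cohomological dimension over $X$. Section \ref{additive} deals with the remaining strata, which have characteristic zero although the ambient stack need not. There we cover an infinitesimal neighbourhood by a unipotent gerbe and push forward a truncated Koszul complex. Finally, in section \ref{characterization} we prove the theorem and draw some consequences.

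\section{Notation and preliminary results}\label{prelim}

\subsection{Derived categories of stacks}\label{facts}

We use the conventions of \cite{Stacks}. In particular, noetherian stacks are quasi-compact and quasi-separated (qcqs). Functors between derived categories are derived, and $f_{*}$ is the right adjoint of $f^{*}$. A qcqs stack is \emph{concentrated} if the cohomology of all quasi-coherent sheaves vanishes above some fixed degree. A morphism is \emph{concentrated} if so are its base changes to affine schemes. We will use the following facts.
\begin{enumerate}[1)]
\item Representable qcqs morphisms are concentrated, and so are morphisms from a concentrated stack to a qcqs stack. The property can be checked on a smooth cover of the target. If $f$ is concentrated, then $f_{*}$ preserves coproducts, commutes with flat base change and satisfies the projection formula. In particular $f^{*}$ preserves compact objects. Compact objects are perfect complexes. See \cite[sections 2 and 4]{HR17}.
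\item A noetherian stack with affine stabilizers is concentrated if its stabilizers of positive characteristic are linearly reductive \cite[Theorem C]{HR15}.
\item For any qcqs morphism $f$, the functor $f_{*}$ is the usual derived functor on bounded below complexes, and the $R^{i}f_{*}$ commute with filtered colimits of quasi-coherent sheaves \cite[Lemma 1.2]{HR17}. Every object of $\cd(X)$ is the homotopy limit of its truncations $\tau_{\geq -n}$ \cite[Appendix B]{HNR}. On a noetherian stack, a quasi-coherent sheaf is the union of its coherent subsheaves, and coherent sheaves extend from open substacks \cite[15.4, 15.5]{LMB}.
\item Let $f:Y'\ra Y$ be flat and representable, and let $Y$ be thickened by a square-zero ideal $J$. The obstruction to extending $f$ to a flat morphism over the thickening lies in $\mathsf{Ext}^{2}(L_{f},f^{*}J)$ \cite[Theorem 1.4]{Olsson}. If $f$ is syntomic, then $L_{f}$ is perfect of amplitude $[-1,0]$. Hence the obstruction vanishes if, moreover, quasi-coherent sheaves on $Y'$ have no higher cohomology.
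\end{enumerate}

\subsection{Recollements}\label{recollements}

Let $Z$ be a closed substack of a noetherian stack $X$, with complement $j:U\ra X$. The complexes supported on $Z$ form a smashing subcategory $\cd_{Z}(X)$, and $\cd(X)$ is a recollement of $\cd(U)$ and $\cd_{Z}(X)$. The associated triangles are
\[\Gamma_{Z}M\ra M\ra j_{*}j^{*}M\ra\Gamma_{Z}M[1],\qquad \Gamma_{Z}M=M\otimes\Gamma_{Z}\co_{X}.\]
They show that an object $F$ is compact provided that $j^{*}F$ is compact and $\Hom(F,?)$ preserves coproducts on $\cd_{Z}(X)$.

\begin{definition}
The pair $(X,Z)$ is \emph{extendable} if:
\begin{enumerate}[1)]
\item $\cd_{Z}(X)$ is generated by objects which are compact in $\cd(X)$,
\item for each compact $P\in\cd(U)$ there is a compact $F\in\cd(X)$ such that $j^{*}F\cong P\oplus P[1]$.
\end{enumerate}
\end{definition}

If $\cd(X)$ is already known to be compactly generated, then 1) implies 2) by the theorem of R.~Thomason and A.~Neeman \cite[Theorem 2.1]{Neeman1996}.

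\subsection{Compact morphisms and Milnor colimits}\label{compact morphisms}

A morphism $\phi:M\ra M'$ in a triangulated category with coproducts is \emph{compact} if its composition with any morphism $M'\ra\coprod_{i}N_{i}$ factors through a finite subcoproduct.

\begin{lemma}
\begin{enumerate}[1)]
\item Let $H$ be a coproduct-preserving homological functor on a compactly generated triangulated category. Every element of $H(N)$ comes from $H(Q)$ along some morphism $Q\ra N$ with $Q$ compact.
\item Let $\cx$ be a smashing subcategory of a compactly generated triangulated category $\ct$. A coproduct-preserving homological functor $H$ on $\cx$ which kills all compact morphisms is zero.
\item If $X$ is a qcqs stack and $\phi:M\ra M'$ is compact in $\cd(X)$, there is an integer $n$ such that $\psi\phi=0$ for every $\psi:M'\ra N$ with $N\in\cd^{\leq -n}(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
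1) is well known, \cf \cite[section 2.3]{HPS}.

2) Let $\ci$ be the ideal of morphisms between compact objects of $\ct$ which factor through an object of $\cx$. By \cite[section 6]{NS}, this ideal is idempotent, and $\cx$ is generated as a localizing subcategory by the Milnor colimits of sequences $C_{0}\ra C_{1}\ra\dots$ in $\ci$. Write each term of such a sequence as $C_{n}\ra M_{n}\ra C_{n+1}$ with $M_{n}\in\cx$. The morphisms $M_{n}\ra M_{n+1}$ are compact, because they factor through $C_{n+1}$. They have the same Milnor colimit as the given sequence, and $H$ takes it to $\varinjlim H(M_{n})=0$.

3) Otherwise, choose $\psi_{n}:M'\ra N_{n}$ with $N_{n}\in\cd^{\leq -n}(X)$ and $\psi_{n}\phi\neq 0$. The coproduct of the $N_{n}$ is also their product, since over an affine chart only finitely many of them contribute to each degree. So the $\psi_{n}$ define a morphism $M'\ra\coprod_{n}N_{n}$, which contradicts the compactness of $\phi$.
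\end{proof}

We say that $\cd(X)$ is \emph{dualizable} if so is its underlying presentable stable $\infty$-category. Equivalently, the latter is a smashing subcategory of a compactly generated stable $\infty$-category (\cf \cite[D.7.3.1]{Lurie}, \cite{Efimov}).

\subsection{Coherent completeness}\label{completeness}

A noetherian stack $W$ is \emph{coherently complete} along a closed substack $W_{0}$, with infinitesimal neighbourhoods $W_{n}$, if $\Coh(W)\ra\varprojlim\Coh(W_{n})$ is an equivalence. This property passes to finite $W$-stacks. We quote two results.

\begin{proposition}
\begin{enumerate}[1)]
\item Let $T$ be a split torus with character group $\Lambda$. Let $(A_{n})_{n\geq 0}$ be an inverse system of noetherian $\Lambda$-graded rings, with $A_{0}$ concentrated in degree $0$, such that $A_{n+1}\ra A_{n}$ is the quotient by the $(n+1)$st power of $\ker(A_{n+1}\ra A_{0})$. Put
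\[A:=\bigoplus_{\chi\in\Lambda}\varprojlim_{n}(A_{n})_{\chi},\qquad J:=\ker(A\ra A_{0}).\]
Then $A^{T}$ is noetherian and $J^{T}$-adically complete, $A$ is of finite type over $A^{T}$, and $A/J^{n+1}=A_{n}$. The stack $[\Spec A/T]$ is coherently complete along $[\Spec A_{0}/T]$, and each of its points specializes into this substack. A compatible system $(M_{n})$ of finitely generated graded modules corresponds to $\bigoplus_{\chi}\varprojlim(M_{n})_{\chi}$.
\item Let $W$ be coherently complete along $W_{0}$, and let $X$ be noetherian with affine stabilizers. If $W$ is excellent, or if $X$ has quasi-affine diagonal, then $\Hom(W,X)\ra\varprojlim\Hom(W_{n},X)$ is an equivalence.
\end{enumerate}
\end{proposition}

Part 1) is the toric case of the effectivity and coherent completeness theorems of \cite{AHR}. In this case they follow from the filtered Nakayama lemma: the associated graded ring is of finite type over $A_{0}$, so its invariants are noetherian and the weight spaces of its finite modules are finite over them. Part 2) is a consequence of Tannaka duality \cite[Theorems 1.1 and 8.4]{HR19}, \cf \cite[Corollary 2.8]{AHR20}.

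\section{A second obstruction}\label{obstruction}

\subsection{Ghost automorphisms}\label{ghosts}

\begin{definition}
Let $V$ be a discrete valuation ring with fraction field $K$, and let $x\in X(V)$. An automorphism $\sigma\neq 1$ of $x$ is a \emph{ghost} if $\sigma_{K}=1$. It is a \emph{wild} ghost if, moreover, $V$ has characteristic $p>0$ and $\sigma^{p}=1$.
\end{definition}

Thus (B) says that $X$ has no wild ghosts. A stack with separated diagonal has no ghosts at all.

\begin{example}
Let $S=\Spec\F_{p}[t]$. Let $N$ be the open subgroup scheme of $(\Z/p)_{S}$ obtained by deleting the non-zero points over $t=0$.
\begin{enumerate}[1)]
\item The quotient $G=(\Z/p)_{S}/N$ is the affine line with a $p$-fold origin, an \'etale group scheme over $S$. The stack $B_{S}G$ is a qcqs smooth Deligne--Mumford stack of dimension one. The section $1\in\Z/p$ defines a wild ghost over $\F_{p}[t]_{(t)}$.
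\item Let $\Gamma\subset\mathbf{G}_{a,S}$ be defined by $z^{p}=t^{p-1}z$, and let $N\ra\Gamma$ be the monomorphism $i\mapsto it$. The stabilizers of $B_{S}(\Gamma/N)$ are trivial, except for $\alpha_{p}$ at the origin. The section $z=t$ defines a wild ghost which is trivial at \emph{both} points of $\Spec\F_{p}[t]_{(t)}$.
\end{enumerate}
\end{example}

Because of the second example, we have to replace $\Z/p$ by a suitable model.

\begin{lemma}
Let $X$ be a qcqs stack with affine stabilizers and with a wild ghost. Then there exist a complete discrete valuation ring $V$ of characteristic $p$, a finite flat group scheme $\Gamma$ over $V$ with $\Gamma_{K}=\Z/p$, and a morphism $h:B_{V}\Gamma\ra X$ such that:
\begin{enumerate}[1)]
\item $h$ is representable on the closed fibre,
\item on the generic fibre, $h$ factors through a point $x_{K}:\Spec K\ra X$.
\end{enumerate}
\end{lemma}
\begin{proof}
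Let $\sigma$ be a wild ghost of $x\in X(V)$. By faithful flatness we may assume that $V$ is complete. Let $t$ be a uniformizer and put $G:=\Aut(x)$. Each $G_{n}:=G\otimes V/t^{n}$ is affine, being a thickening of an affine scheme. Recall that morphisms from the spectrum of a finite $V$-algebra to the algebraic space $G$ are the same as compatible families of morphisms modulo all $t^{n}$.

The homomorphism $(\Z/p)_{V}\ra G$ given by $\sigma$ induces a map $\varprojlim\co(G_{n})\ra V^{\Z/p}$. Its image $C$ is finite and free over $V$, hence complete, and so it is a Hopf subalgebra. We have $C\neq V$ because $\sigma\neq 1$. As $p$ is prime, $\Gamma:=\Spec C$ has generic fibre $\Z/p$. By construction there are compatible closed immersions of groups $\Gamma\otimes V/t^{n}\ra G_{n}$. They come from a homomorphism $\Gamma\ra G$ through which $(\Z/p)_{V}\ra G$ factors, and which is therefore trivial over $K$. It defines $h$.
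\end{proof}

\subsection{Vanishing of compact morphisms}\label{vanishing}

\begin{proposition}
In the situation of Lemma \ref{ghosts}, the functor $H^{0}x_{K}^{*}$ kills every compact morphism of $\cd(X)$. In particular, $\cd(X)$ is not equivalent to a smashing subcategory of any compactly generated triangulated category.
\end{proposition}
\begin{proof}
Let $j:B_{K}\Gamma\ra B_{V}\Gamma$ be the generic fibre. Regard $K=j_{*}\co$ and $N:=K/V$ as sheaves on $B_{V}\Gamma$. The sheaf $N$ is a union of finite extensions of sheaves on the closed fibre, and the closed fibre is representable over $X$. By facts 1) and 3) of subsection \ref{facts}, the complex $h_{*}N$ is bounded.

Let $\phi:M\ra M'$ be compact. By part 3) of Lemma \ref{compact morphisms} and adjunction, we can fix $m\geq 0$ such that
\begin{equation}\label{kills}
\psi\circ h^{*}\phi=0\quad\text{for every }\psi:h^{*}M'\ra N[m].
\end{equation}
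Suppose that $H^{0}x_{K}^{*}\phi\neq 0$. The morphism $j^{*}h^{*}\phi$ is pulled back from $\Spec K$. So there are morphisms $s_{K}:\co\ra j^{*}h^{*}M$ and $\lambda:j^{*}h^{*}M'\ra\co$ whose composition through $j^{*}h^{*}\phi$ is the identity. We regard $\lambda$ as a morphism $h^{*}M'\ra K$.

Since $K$ has characteristic $p$, there is a non-zero class $u\in H^{m}(\Z/p,K)$. It defines a morphism $u:K\ra K[m]$. For $a\geq 0$ consider
\[\psi_{a}:h^{*}M'\overset{\lambda}{\longrightarrow}K\overset{t^{-a}u}{\longrightarrow}K[m]\longrightarrow N[m].\]
The morphism $\psi_{a}\circ h^{*}\phi$ factors uniquely through $\tau_{\geq -m}h^{*}M$. On bounded below complexes, cohomology commutes with inverting $t$. Hence, for some $c$, the section $t^{c}s_{K}$ extends to a morphism $s:\co\ra\tau_{\geq -m}h^{*}M$. The composition of these two morphisms is the image of $t^{c-a}u$ under
\[H^{m}(\Gamma,K)\ra H^{m}(\Gamma,K/V).\]
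The kernel of this map is the image of the finitely generated $V$-module $H^{m}(\Gamma,V)$. It does not contain $t^{c-a}u$ for large $a$, and this contradicts \eqref{kills}.

The last assertion follows from part 2) of Lemma \ref{compact morphisms}, since $H^{0}x_{K}^{*}\co_{X}\neq 0$.
\end{proof}

\section{Strata of toric type}\label{toric}

In this section $X$ satisfies $(*)$, and $Z$ is a closed substack with ideal $I$ and complement $j:U\ra X$. We assume that $Z$ is of \emph{toric type}. This means that there is a finite syntomic surjection $B_{S}T\ra Z$, where $S=\Spec A_{0}$ is affine and $T$ is a split torus. We write $X_{n}$ for the closed substack defined by $I^{n+1}$.

\subsection{Algebraizing the formal neighbourhood}\label{algebraizing}

\begin{proposition}
There exist a noetherian stack $\wt X$ with affine diagonal, a flat morphism $\rho:\wt X\ra X$ and a finite flat surjection $\pi:[\Spec A/T]\ra\wt X$ such that:
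\begin{enumerate}[1)]
\item $\rho$ is an isomorphism over each $X_{n}$,
\item every point of $\wt X$ specializes to a point of $\wt Z:=\rho^{-1}(Z)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{First step: deforming the cover.} Quasi-coherent sheaves on $B_{S}T$, and on its nilpotent thickenings, have no higher cohomology. By fact 4) of subsection \ref{facts}, the morphism $B_{S}T\ra Z$ extends to compatible flat morphisms $X'_{n}\ra X_{n}$, which are again finite and syntomic. For the same reason line bundles lift, and hence so does the $T$-torsor $S\ra B_{S}T$. Thus $X'_{n}=[\Spec A_{n}/T]$ for a system $(A_{n})$ as in Proposition \ref{completeness}. Let $A$ and $J$ be as defined there.

\emph{Second step: the groupoid.} Let $R_{n,m}$ be the $(m+1)$-fold fibre product of $\Spec A_{n}$ over $X_{n}$. It is an affine scheme with an action of $T^{m+1}$. Through any of its projections, it is a $T^{m}$-torsor over a finite flat $A_{n}$-scheme. Put
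\[R_{m}:=\Spec\bigoplus_{\chi\in\Lambda^{m+1}}\varprojlim_{n}\co(R_{n,m})_{\chi}.\]
The structure maps of the groupoids $R_{n,\bullet}$ respect the gradings, and so they induce maps between the $R_{m}$.

Fix a projection. Each weight space of $\co(R_{n,m})$ for the other $m$ copies of $T$ is a finitely generated projective graded $A_{n}$-module. By Proposition \ref{completeness}, the corresponding weight space of $\co(R_{m})$ is a finitely generated projective graded $A$-module which lifts all of these. A graded morphism between such modules is invertible as soon as it is so modulo $J$. We deduce that:
\begin{enumerate}[a)]
\item $R_{m}$ is a $T^{m}$-torsor over a finite flat $A$-scheme, through any projection,
\item $R_{m}$ is the $m$-fold fibre product of $R_{1}$ over $\Spec A$,
\item the two inverse images of $J$ in $R_{1}$ coincide, and $J^{n+1}$ cuts out $R_{n,1}$.
\end{enumerate}
Therefore $R_{1}\rightrightarrows\Spec A$ is a flat groupoid of finite presentation. Let $\wt X$ be its quotient stack. The base change of $\pi:[\Spec A/T]\ra\wt X$ to $\Spec A$ is $R_{1}/T$, so $\pi$ is finite, flat and surjective. The ideal $J$ descends to an ideal $\wt I$ of $\wt X$, and $\wt I^{n+1}$ defines $X_{n}$. By Proposition \ref{completeness}, every point of $\wt X$ specializes into $X_{0}$.

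\emph{Third step: the morphism $\rho$.} The stacks $[R_{m}/T^{m+1}]$ are finite over $[\Spec A/T]$, hence coherently complete. If $X$ is of finite type over an excellent ring $k$, then so is $A_{0}$, and $A^{T}$ is a quotient of an adic completion of a polynomial ring over $k$. By \cite{KS}, these stacks are then excellent. In both cases of $(*)$, part 2) of Proposition \ref{completeness} gives compatible morphisms $[R_{m}/T^{m+1}]\ra X$. They descend to a morphism $\rho:\wt X\ra X$ which extends the inclusions $X_{n}\ra X$.

We have $I\co_{\wt X}+\wt I^{2}=\wt I$, and so $I\co_{\wt X}=\wt I$ by Nakayama's lemma. This proves 1) and 2). By the local criterion, $\rho$ is flat at the points of $\wt Z$. By 2), it is flat everywhere.
\end{proof}

\subsection{Specializing automorphisms}\label{specializing}

Although $\rho$ is an isomorphism along $Z$, it need not be representable. For the first stack in Example \ref{ghosts} we get $\wt X=B(\Z/p)$ over $\F_{p}[[t]]$. Condition (B) is what controls this phenomenon.

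\begin{proposition}
If $X$ has no wild ghosts, then $\rho$ is concentrated.
\end{proposition}
\begin{proof}
Let $\ck\ra\wt X$ be the relative inertia of $\rho$. It is a group of finite type which is trivial over $\wt Z$. Its sheaf of invariant differentials is coherent and vanishes along $\wt Z$, so it is zero. Hence $\ck$ is unramified, and its fibres are finite \'etale groups.

The base change of $\wt X$ to an affine chart of $X$ is noetherian, and its stabilizers are fibres of $\ck$. By fact 2) of subsection \ref{facts}, it suffices to prove that no geometric fibre of $\ck$ of characteristic $p>0$ has an element of order $p$. Suppose that there is one, over a point $y$.

\emph{First step: choosing an arc.} The point $y$ specializes into $\wt Z$, and generizations lift along the flat surjection $\Spec A\ra\wt X$. So there are primes $\mathfrak{p}\subsetneq\mathfrak{q}$ of $A$ with $\mathfrak{p}$ over $y$ and $J\subset\mathfrak{q}$. Over a finite extension $L$ of $\kappa(\mathfrak{p})$ we get a point $a:\Spec L\ra\Spec A$ and an automorphism $c\in R_{1}(L)$ of $a$, of order $p$, which lies in $\ck$. Choose a discrete valuation of $L$ dominating $(A/\mathfrak{p})_{\mathfrak{q}}$. Extend it to a valuation $v:\overline{L}^{\times}\ra\Q$, with valuation ring $\overline{V}$. The arrow $c$ need not be defined over $\overline{V}$. We will conjugate it into one which is, by a barycentre argument modelled on the fixed point lemma of Bruhat and Tits.

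\emph{Second step: convexity.} An element $\tau\in T(\overline{L})$ has a valuation $v(\tau)\in\Hom(\Lambda,\Q)$, and every value occurs. For $\tau,\tau'\in T(\overline{L})$ we have the arrow $\tau'c\tau^{-1}$ from $\tau a$ to $\tau'a$. Define two sets:
\begin{enumerate}[a)]
\item $\Omega$ consists of the $v(\tau)$ such that $\tau a$ is a $\overline{V}$-point of $\Spec A$ with closed point over $\wt Z$.
\item $\Omega_{c}$ consists of the pairs $(v(\tau'),v(\tau))$ such that $v(\tau)\in\Omega$ and $\tau'c\tau^{-1}\in R_{1}(\overline{V})$.
\end{enumerate}
These conditions can be tested on homogeneous elements of $A$, of $J$ and of $\co(R_{1})$, where they become affine inequalities in $v(\tau)$ and $v(\tau')$. Hence they depend only on the valuations, and both sets are convex over $\Q$. Moreover $0\in\Omega$, and $\Omega_{c}\subset\Omega\times\Omega$ because $\wt Z$ is a substack.

For each $\mu\in\Omega$ there is $\mu'$ with $(\mu',\mu)\in\Omega_{c}$. This is the valuative criterion for the finite source map $R_{1}/T\ra\Spec A$, together with the triviality of $T$-torsors over $\overline{V}$. So we can find $\mu_{i}=v(\tau_{i})$, for $0\leq i\leq p$, with $(\mu_{i+1},\mu_{i})\in\Omega_{c}$. The composition of the corresponding $p$ arrows is $\tau_{p}c^{p}\tau_{0}^{-1}=\tau_{p}\tau_{0}^{-1}$, and it lies in $R_{1}(\overline{V})$. The morphism $T\times\Spec A\ra R_{1}$ is a closed immersion, being a base change of the diagonal of $\pi$. Thus $\tau_{p}\tau_{0}^{-1}\in T(\overline{V})$, \ie $\mu_{p}=\mu_{0}$. By convexity, the average $\mu$ of $\mu_{0},\dots,\mu_{p-1}$ satisfies $(\mu,\mu)\in\Omega_{c}$.

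\emph{Third step: the ghost.} Choose $\tau$ with $v(\tau)=\mu$, defined over a finite extension $L'$ of $L$. Then $V:=\overline{V}\cap L'$ is a discrete valuation ring of characteristic $p$. The arrow $g:=\tau c\tau^{-1}$ is an automorphism of order $p$ of a $V$-point of $\wt X$ whose closed point lies in $\wt Z$. Its image $\sigma:=\rho(g)$ is trivial over $L'$ and satisfies $\sigma^{p}=1$. If $\sigma=1$, then $g$ is a section of the unramified group $\ck$ which is trivial at the closed point, and so $g=1$. Therefore $\sigma$ is a wild ghost, a contradiction.
\end{proof}

\subsection{Extending compact objects}\label{toric extension}

The next argument is the Mayer--Vietoris gluing of \cite{HR17, HR23}.

\begin{corollary}
If $X$ has no wild ghosts, then $(X,Z)$ is extendable.
\end{corollary}
\begin{proof}
The characters of $T$ compactly generate $\cd([\Spec A/T])$. Their tensor products with the Koszul complex on homogeneous generators of $J$ generate the complexes supported on $V(J)$. The right adjoint $\pi^{\times}$ of $\pi_{*}$ satisfies $\pi_{*}\pi^{\times}=\sHom(\pi_{*}\co,?)$. So it is conservative, and it preserves coproducts and supports. Applying $\pi_{*}$, we see that $\cd(\wt X)$ and $\cd_{\wt Z}(\wt X)$ are generated by compact objects of $\cd(\wt X)$.

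Next, $\rho^{*}$ and $\rho_{*}$ are mutually inverse equivalences between $\cd_{Z}(X)$ and $\cd_{\wt Z}(\wt X)$. Indeed, by Proposition \ref{algebraizing} the unit and the counit are invertible on sheaves killed by a power of $I$. Hence they are invertible on all sheaves supported on $Z$ or on $\wt Z$. Since $\rho$ is flat and concentrated, both functors have finite amplitude, and the same follows for all complexes. By subsection \ref{recollements}, the images of the compact generators of $\cd_{\wt Z}(\wt X)$ are compact in $\cd(X)$. This proves condition 1).

Let $P\in\cd(U)$ be compact and put $P':=P\oplus P[1]$. As $\rho$ is concentrated, the pullback of $P$ to $\rho^{-1}(U)$ is compact. So the pullback of $P'$ extends to a compact object $Q\in\cd(\wt X)$. By flat base change we have a triangle
\[\Gamma_{\wt Z}Q\ra Q\ra\rho^{*}j_{*}P'\overset{\partial}{\ra}\Gamma_{\wt Z}Q[1].\]
Let $F$ be the cocone of the morphism $j_{*}P'\ra\rho_{*}\Gamma_{\wt Z}Q[1]$ adjoint to $\partial$. Then $j^{*}F\cong P'$ and $\rho^{*}F\cong Q$. For $N\in\cd_{Z}(X)$ we have
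\[\Hom(F,N)=\Hom(F,\rho_{*}\rho^{*}N)=\Hom(Q,\rho^{*}N),\]
which preserves coproducts. Hence $F$ is compact.
\end{proof}

\section{Strata of additive type}\label{additive}

In this section $X$ is noetherian with affine stabilizers, and $Z$ is a closed substack with ideal $I$ and complement $j:U\ra X$. We assume that $Z$ is of \emph{additive type}, by which we mean the following:
\begin{enumerate}[1)]
\item $Z$ is a $\Q$-stack, and $I/I^{2}$ is locally free of constant rank $r$ on $Z$.
\item There is a finite \'etale surjection $B_{S}G\ra Z$, where $S=\Spec A_{0}$ is affine and $G=N\rtimes H_{S}$ is a closed subgroup of some $\mathsf{GL}_{n,S}$. Here $H$ is a split connected reductive group over $\Q$, and $N=\exp(\fn)$ for a direct summand $\fn$ of the module of strictly upper triangular matrices.
\end{enumerate}
The deformation argument of section \ref{toric} is not available for $G$, because $N$ has higher cohomology. We will work at a finite order and enlarge the unipotent radical.

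\subsection{Unipotent covers}\label{covers}

\begin{proposition}
Let $m\geq 2$, and let $Y$ be the closed substack defined by $I^{m}$. There is a smooth surjection $f:Y'=[\Spec A/G']\ra Y$ of finite type, where $G'$ is an affine algebraic group over $\Q$, such that:
\begin{enumerate}[1)]
\item the functors $R^{i}f_{*}$ preserve coherence,
\item there are a vector bundle $E$ on $Y'$ and an epimorphism $s:E\ra I\co_{Y'}$ which induces an isomorphism $E/IE\cong I\co_{Y'}/I^{2}\co_{Y'}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Notice that $Y$ is a $\Q$-stack. Finite \'etale covers extend along nilpotent thickenings, so we may assume that $Z=B_{S}G$.

\emph{First step: a slice.} The morphism $B_{S}H\ra Z\times BH$ is smooth and affine, and its source has no higher quasi-coherent cohomology. By fact 4) of subsection \ref{facts}, it extends to a smooth affine morphism over $Y\times BH$. In other words, there is a smooth affine morphism $q:W\ra Y$ with $W\times_{Y}Z=S$, and $H$ acts on $W$ over $Y$. As a thickening of $S$, the stack $W$ is an affine scheme $\Spec A$. Let $\fm:=\ker(A\ra A_{0})$. By the same vanishing, $\fm/\fm^{2}$ lifts to an $H$-equivariant finitely generated projective $A$-module $E$, and its identity lifts to an equivariant epimorphism $s:E\ra\fm$.

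\emph{Second step: a Lie algebra.} Put $\ca:=q_{*}\co_{W}$. The $\co_{Y}$-linear derivations of $\ca$ are the sections of the relative tangent bundle of $q$. Since $W$ is affine, they surject onto the $\co_{Z}$-linear derivations of $\ca/I\ca$, which form $\Lie G$. Each of them induces a derivation of $A=\Gamma(Y,\ca)$ which preserves $\fm$.

Let $\fd$ be the Lie algebra over $\Q$ of pairs $(\xi,\nabla)$, where $\xi$ is such a derivation with image in $\fn\subset\Lie G$, and $\nabla$ is an additive endomorphism of $E$ such that
\[\nabla(ae)=\xi(a)e+a\nabla(e),\qquad s\nabla=\xi s.\]
Every such $\xi$ occurs in a pair. Indeed, as $E$ is projective there is some $\nabla$ satisfying the first identity. Then $s\nabla-\xi s:E\ra\fm$ is $A$-linear, so it equals $s\theta$ for some $A$-linear endomorphism $\theta$, and we replace $\nabla$ by $\nabla-\theta$. Hence $\fd\ra\fn$ is surjective.

The elements of $\fd$ are vector fields on $\Spec\mathsf{Sym}_{A}E$ relative to $Y$. These vector fields form a rational $H$-module, and $\fd$ is stable under the dense subgroup $H(\Q)$. So $\fd$ is a rational $H$-module. Choose a finite-dimensional $H$-submodule $\Xi\subset\fd$ whose image generates the $A_{0}$-module $\fn$.

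\emph{Third step: nilpotence.} Say that $\Xi$ is \emph{locally nilpotent} on a module if each element is killed by all sufficiently long products of elements of $\Xi$. This property passes to subquotients, extensions and tensor products.

Consider the finitely generated $A$-algebra $C:=q^{*}\ca=\co(W\times_{Y}W)$, on which $\Xi$ acts $A$-linearly. On $C/\fm C=\co(G)$ it acts through the invariant derivations given by $\fn$. These are nilpotent on the span of the matrix coefficients, and they kill the determinant. So $\Xi$ is locally nilpotent on $\co(G)$. As $\fm^{i}C/\fm^{i+1}C$ is a quotient of $\fm^{i}\otimes_{A}\co(G)$, it is locally nilpotent on $C$. By faithful flatness, it is locally nilpotent on the sections of $\ca$ over any affine chart, and on $A$. Therefore it is so on $E/\fm E\cong\fm/\fm^{2}$, and then on $E$.

An element of $\fd$ which kills a set of generators of the $A$-algebra $C$ and a set of generators of the $A$-module $E$ is zero. Hence all sufficiently long brackets of elements of $\Xi$ vanish. So the Lie algebra $\fn'$ generated by $\Xi$ is nilpotent, finite-dimensional and $H$-stable. Exponentiating, we get an action of $G':=\exp(\fn')\rtimes H$ on $W$ over $Y$, and an action on $E$ for which $s$ is equivariant. Put $Y':=[W/G']$. The induced morphism $f:Y'\ra Y$ is smooth and surjective because $q$ is, and 2) holds.

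\emph{Fourth step: coherence.} Over $Z$, the action is given by a homomorphism $G'_{S}\ra\Aut_{Z}(S)=G$. It is the identity on $H_{S}$, and on the unipotent radicals it is the exponential of the surjection $\fn'\otimes A_{0}\ra\fn$. So it is smooth and surjective, with kernel $N''=\exp(\fn'')$ for a finitely generated projective $A_{0}$-module $\fn''$. The base change of $f$ along $S\ra Y$ is $B_{S}N''\ra S$.

Filtering by powers of $I$, it suffices to prove that $H^{i}(N'',M)$ is finitely generated over $A_{0}$ for each finitely generated $N''$-module $M$. As a scheme, $N''$ is a vector bundle over the $\Q$-scheme $S$. Hence its de Rham complex is an $A_{0}$-split resolution of $A_{0}$. Tensoring with $M$, we get a resolution of $M$ by coinduced modules. Their invariants are the finitely generated modules $\bigwedge^{i}(\fn'')^{\vee}\otimes M$, and this proves 1).
\end{proof}

\subsection{Perfect complexes supported on the stratum}\label{koszul}

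\begin{proposition}
The functor $\RG(X,?)$ preserves coproducts on $\cd_{Z}(X)$, and $\cd_{Z}(X)$ is generated by perfect complexes. These are compact in $\cd(X)$.
\end{proposition}
\begin{proof}
By fact 2) of subsection \ref{facts}, $Z$ has finite cohomological dimension $d$. A quasi-coherent sheaf supported on $Z$ is a union of finite extensions of $\co_{Z}$-modules, so it has no cohomology above degree $d$. By fact 3), we get $H^{i}(X,M)=H^{i}(X,\tau_{\geq i-d}M)$ for $M\in\cd_{Z}(X)$, and this functor preserves coproducts. It follows that perfect complexes supported on $Z$ are compact.

\emph{First step: truncating the Koszul complex.} Choose a smooth morphism $\Spec B\ra X$ whose image contains $Z$, such that $J:=IB$ is generated by elements $y_{1},\dots,y_{r}$ whose classes form a basis of $J/J^{2}$. Let $K$ be their Koszul complex. Following J.-P.~Serre \cite[IV.A]{Serre}, filter it by $F^{m}K_{i}:=J^{m-i}K_{i}$, where $J^{l}=B$ for $l\leq 0$. Then $\bigoplus_{m}F^{m}K$ is the Koszul complex of $y_{1}z,\dots,y_{r}z$ over $B[Jz,z^{-1}]$. Its homology is finitely generated and killed by $Jz$, so it vanishes for large $m$. Fix $m\geq 2$ with $F^{m}K$ acyclic. Then $K$ is quasi-isomorphic to the complex of $B/J^{m}$-modules $K/F^{m}K$.

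Take $Y'$, $E$ and $s$ as in Proposition \ref{covers}, for this $m$. The stack $Y'$ is concentrated, and hence so is $g:Y'\ra X$. Let $\overline{K}$ be the complex on $Y'$ with terms
\[\overline{K}_{i}:=\textstyle\bigwedge^{i}E\big/I^{m-i}\bigwedge^{i}E\]
and differential given by contraction with $s$.

Let $\Spec C\ra Y'\times_{X}\Spec B$ be a smooth surjection, so that $C$ is faithfully flat over $B/J^{m}$. Lift the $y_{i}$ along $s$ to elements of $E_{C}$. These form a basis, because they do so modulo the nilpotent ideal $JC$. Thus $\overline{K}_{C}\cong(K/F^{m}K)\otimes_{B/J^{m}}C$, and for every $M\in\cd(B)$ we get
\begin{equation}\label{local}
H^{*}\big((\overline{K}\otimes g^{*}M)_{C}\big)\cong H^{*}(K\otimes_{B}M)\otimes_{B/J^{m}}C.
\end{equation}

\emph{Second step: perfectness.} For a finite-dimensional representation $\cv$ of $G'$, put $P_{\cv}:=g_{*}(\overline{K}\otimes\cv)$. It is supported on $Z$, and by Proposition \ref{covers} it has bounded coherent cohomology. Let $M$ be a $B$-module. By \eqref{local}, base change and the projection formula, the complex $(P_{\cv})_{B}\otimes_{B}M$ has no cohomology in degrees $<-r$. So $P_{\cv}$ has finite Tor-dimension, and it is perfect.

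\emph{Third step: generation.} Let $M\in\cd_{Z}(X)$ be right orthogonal to all the shifts of the duals $P_{\cv}^{\vee}$. By the projection formula,
\[\RG(Y',\cv\otimes\overline{K}\otimes g^{*}M)=0\quad\text{for every }\cv.\]
The regular representation of $G'$ is a Milnor colimit of such $\cv$, and it is the direct image of $\co$ along $\Spec A\ra Y'$. As $Y'$ is concentrated, the pullback of $\overline{K}\otimes g^{*}M$ to $\Spec A$ vanishes. Hence $\overline{K}\otimes g^{*}M=0$. By \eqref{local} we get $K\otimes_{B}M_{B}=0$. Since $M_{B}$ is supported on $V(J)$, it is zero, and so $M=0$.
\end{proof}

\subsection{Extending compact objects}\label{additive extension}

We cannot invoke the theorem of Thomason and Neeman here, since we do not yet know that $\cd(X)$ is compactly generated. A.~Efimov \cite{Efimov} has shown that dualizability of the middle term of a recollement is a sufficient substitute. The proposition below is an analogue of his result, in which the required morphisms are constructed by hand.

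By a \emph{denominator} we mean a perfect complex $D$ together with a morphism $\co_{X}\ra D$ which is invertible over $U$.

\begin{lemma}
For each $M\in\cd(X)$ and each $\delta\in H^{0}(U,M)$, there is a denominator $D$ such that $\delta$ extends to an element of $H^{0}(X,M\otimes D)$.
\end{lemma}
\begin{proof}
By Proposition \ref{koszul}, the functor $H^{1}(X,M\otimes ?)$ preserves coproducts on $\cd_{Z}(X)$. So, by part 1) of Lemma \ref{compact morphisms}, the boundary $\partial\delta\in H^{1}(X,M\otimes\Gamma_{Z}\co_{X})$ comes from a class $o\in H^{1}(X,M\otimes Q)$. Here $Q$ is a perfect complex supported on $Z$, with a morphism to $\Gamma_{Z}\co_{X}$. Let $D$ be the cone of $Q\ra\co_{X}$. The image of $o$ in $H^{1}(X,M)$ is zero, so $o$ is the boundary of some $t\in H^{0}(X,M\otimes D)$. Then $t|_{U}$ and $\delta$ have the same boundary. They differ by a class coming from $H^{0}(X,M)$, and we correct $t$ by this class.
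\end{proof}

\begin{proposition}
The pair $(X,Z)$ is extendable.
\end{proposition}
\begin{proof}
Condition 1) is Proposition \ref{koszul}. Let $P\in\cd(U)$ be compact. We will use that, for complexes $M,M'$ with bounded coherent cohomology, $\sHom(M,M')$ has quasi-coherent cohomology and commutes with restriction to $U$.

\emph{First step: a coherent extension.} Every complex with bounded coherent cohomology on $U$ extends to such a complex on $X$. For a sheaf this is fact 3) of subsection \ref{facts}. By the lemma, a morphism $j^{*}M\ra j^{*}M'$ extends to a morphism $M\ra M'\otimes D$. So the objects which extend are closed under cones. Let $M_{0}$ be an extension of $P$.

\emph{Second step: a sequence of morphisms.} Suppose that $M_{i}$ extends $P$, and put $M_{i}^{\vee}:=\sHom(M_{i},\co_{X})$. Since $P$ is perfect, its identity is an element of $H^{0}(U,M_{i}^{\vee}\otimes M_{i})$. By the lemma it extends to a class
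\[t_{i}\in H^{0}(X,M_{i}^{\vee}\otimes M_{i+1}),\qquad M_{i+1}:=M_{i}\otimes D_{i}.\]
By evaluation, $t_{i}$ defines a morphism $\phi_{i}:M_{i}\ra M_{i+1}$ which restricts to the identity of $P$. It has two properties:
\begin{enumerate}[a)]
\item For $N\in\cd_{Z}(X)$ and any $h:M_{i+1}\ra N$, the composition $h\phi_{i}$ factors through a perfect complex supported on $Z$.
\item Over each affine chart, $\phi_{i}$ factors through a perfect complex.
\end{enumerate}
For a), apply part 1) of Lemma \ref{compact morphisms} to the functor $H^{0}(X,M_{i}^{\vee}\otimes ?)$ on $\cd_{Z}(X)$ and to the class $(1\otimes h)t_{i}$. For b), apply it to the class $t_{i}$ in the derived category of the chart.

\emph{Third step: extracting an object.} Apply a) to $\phi_{1}$ and to the composition $M_{2}\ra j_{*}P\ra\Gamma_{Z}M_{0}[1]$. We find that $M_{1}\ra j_{*}P\ra\Gamma_{Z}M_{0}[1]$ factors through a perfect complex $Q$ supported on $Z$. Form a triangle
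\[L\overset{\iota}{\ra}M_{1}\ra Q\ra L[1].\]
The composition $L\ra M_{1}\ra j_{*}P$ then lifts to a morphism $\psi:L\ra M_{0}$. Let $F$ be the cone of
\[\iota-\phi_{0}\psi:L\ra M_{1}.\]
Over $U$ this is the zero morphism $P\ra P$, and so $j^{*}F\cong P\oplus P[1]$.

Now pass to an affine chart, and to the Verdier quotient of its derived category by the perfect complexes. There $\iota$ is invertible, and $\phi_{0}$ is zero by b). Hence $F$ vanishes in the quotient, \ie $F$ is perfect. Finally, $\Hom(F,?)=H^{0}(X,F^{\vee}\otimes ?)$ preserves coproducts on $\cd_{Z}(X)$, by Proposition \ref{koszul}. As $j^{*}F$ is compact, so is $F$.
\end{proof}

\section{The characterization}\label{characterization}

\subsection{Choosing a stratum}\label{strata}

\begin{lemma}
Let $X$ be a noetherian stack with affine stabilizers which satisfies \emph{(A)}, and let $U\neq X$ be an open substack. There is an open substack $X_{1}\supsetneq U$ in which the reduced complement $Z$ of $U$ is of toric type or of additive type.
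\end{lemma}
\begin{proof}
We may delete from $X$ any proper closed subset of $X\setminus U$. So we may assume that $Z$ is irreducible, that $I/I^{2}$ is locally free, and that $Z$ is a gerbe over an integral affine scheme $S_{0}$ \cite[Tag 06RC]{Stacks}. Any finite extension of the function field of $S_{0}$ spreads out, after shrinking $S_{0}$, to a finite syntomic surjection $S\ra S_{0}$. This surjection can be taken \'etale if the field has characteristic zero.

Take the extension so large that $Z\times_{S_{0}}S=B_{S}G$, with $G$ flat and affine, and that the reduced identity component of the geometric generic fibre of $G$ is defined and split over the function field of $S$. In what follows we shrink $S_{0}$ as needed.

If this component is a torus $T$, it spreads out to a closed subgroup of $G$ with $G/T$ finite and flat over $S$. Flat group schemes of finite presentation are syntomic, and $G\ra G/T$ is smooth and surjective. So $G/T$ is syntomic over $S$, and $B_{S}T\ra Z$ is a finite syntomic surjection.

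Otherwise this component contains $\Ga$, which spreads out to a closed subgroup of $G$. By (A), all the points of $S$ have characteristic zero. At the generic point, choose a Levi decomposition $G^{0}=N\rtimes H$ and a faithful representation in which $N$ is upper unitriangular. Spreading these out, we see that the finite \'etale surjection $B_{S}G^{0}\ra Z$ exhibits $Z$ as being of additive type.
\end{proof}

\subsection{The main theorem}\label{main}

\begin{theorem}
Let $X$ be a noetherian algebraic stack with affine stabilizers. Assume that $X$ is of finite type over an excellent ring, or that its diagonal is quasi-affine. The following assertions are equivalent:
\begin{enumerate}[1)]
\item For every closed subset $Y$ of $X$, the category $\cd_{Y}(X)$ is generated by objects which are compact in $\cd(X)$.
\item $\cd(X)$ is compactly generated.
\item $\cd(X)$ is dualizable.
\item $X$ is not poorly stabilized and has no wild ghosts.
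\end{enumerate}
\end{theorem}
\begin{proof}
$1)\Rightarrow 2)\Rightarrow 3)$ is clear.

$3)\Rightarrow 4)$ There are no wild ghosts, by Proposition \ref{vanishing}. If $X$ is poorly stabilized, there is a quasi-affine morphism $f:B_{k}\Ga\ra X$ with $k$ a field of positive characteristic \cite[section 4]{HNR}. Then $\cd(B_{k}\Ga)$ is the category of modules over the algebra $f_{*}\co$ in $\cd(X)$, and so it is dualizable. This contradicts the theorem of \cite{Stefanich} recalled in the introduction. (For the implication $2)\Rightarrow 4)$ one can quote \cite[Theorem 1.1]{HNR} instead.)

$4)\Rightarrow 1)$ Let $U$ be maximal among the open substacks containing $X\setminus Y$ for which $\cd_{Y\cap U}(U)$ is generated by compact objects of $\cd(U)$. Suppose that $U\neq X$. Take $X_{1}$ and $Z$ as in Lemma \ref{strata}, so that $Z\subset Y$. The stack $X_{1}$ inherits all the hypotheses. By Corollary \ref{toric extension} and Proposition \ref{additive extension}, the pair $(X_{1},Z)$ is extendable.

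For each compact generator $P$ of $\cd_{Y\cap U}(U)$, choose a compact extension $F_{P}$ of $P\oplus P[1]$ to $X_{1}$. It is supported on $Y\cap X_{1}$. We claim that the $F_{P}$, together with the compact generators of $\cd_{Z}(X_{1})$, generate $\cd_{Y\cap X_{1}}(X_{1})$. Indeed, let $M$ be an object of this category which is right orthogonal to all their shifts. Then $\Gamma_{Z}M=0$, and so $M\cong j_{*}j^{*}M$. Hence
\[\Hom(P\oplus P[1],j^{*}M[n])=\Hom(F_{P},M[n])=0\]
for all $P$ and $n$, which gives $M=0$. This contradicts the maximality of $U$.
\end{proof}

\subsection{Consequences}\label{consequences}

\begin{corollary}
Let $X$ satisfy $(*)$.
\begin{enumerate}[1)]
\item If the diagonal of $X$ is separated, then $\cd(X)$ is compactly generated if and only if $X$ is not poorly stabilized.
\item If the diagonal of $X$ is quasi-finite, then $\cd(X)$ is compactly generated if and only if $X$ has no wild ghosts. In this case it has a single compact generator.
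\end{enumerate}
\end{corollary}
\begin{proof}
Condition (B) is automatic in 1), and condition (A) is automatic in 2). In 2), all the strata given by Lemma \ref{strata} are of toric type with $T=1$. The proof of Corollary \ref{toric extension} then gives a single compact generator of $\cd_{Z}(X_{1})$. So the induction in Theorem \ref{main} can be carried out with finite sets of generators.
\end{proof}

\begin{example}
\begin{enumerate}[1)]
\item The two stacks of Example \ref{ghosts} have finite stabilizers, and their derived categories are neither compactly generated nor dualizable. The first one is regular, so its derived category has a perfect generator by \cite{Lank}. By Proposition \ref{vanishing}, all its compact objects vanish at the generic point.
\item Replace $\F_{p}[t]$ and $t$, in the first of these stacks, by $\Z_{p}$ and $p$. The resulting stack still has a ghost of order $p$, but it has no wild ghost. So its derived category is compactly generated.
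\end{enumerate}
\end{example}

\end{document}
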